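\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pen}{\operatorname{pen}}

\begin{document}

\begin{center}
{\Large\bf Exact minimax rates for isotonic matrices,\\ with or without unknown permutations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We estimate a matrix, or an array of higher order, that is monotone along each
axis, possibly after unknown permutations of its indices. The known upper and
lower bounds on the minimax squared error differ by logarithmic factors. We show
that least squares with a complexity penalty accumulated level by level attains
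the lower bound up to a constant. This holds for every shape of array and every
signal-to-noise ratio, without knowledge of the range of the signal. In
particular, the exact rate is $n^{-1/2}$ for bivariate isotonic regression with
$n$ observations, and $1/m$ for strongly stochastically transitive comparisons
among $m$ items. The argument also proves a conjecture of Gao and Wellner on the
entropy of monotone functions.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the estimation of a monotone array from noisy observations of
its entries. For a bounded monotone \textit{sequence} of length $n$, the minimax
mean squared error per entry has exact order $n^{-2/3}$; see Zhang (2002). For a
square \textit{matrix} with $n$ entries the rate is known to be $n^{-1/2}$ up to a
power of $\log n$. There is a similar gap when the order of the rows and columns
is unknown, as it is in models for ranking and crowd labelling. To our knowledge it
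has remained open, in both problems, whether a logarithm belongs in the rate.

Our goal is to show that it does not, by constructing an estimator that is exactly
rate-optimal and adapts to the size of the signal. Let $d\ge2$ and
$n_1\ge\dots\ge n_d\ge1$, and put $n=n_1\cdots n_d$. We observe
\begin{equation}\label{eq:model}
y_x=\theta_x+\epsilon z_x,\qquad
x\in\mathbb{L}=\prod_{i=1}^d\{0,\dots,n_i-1\},
\end{equation}
where $\epsilon$ is known and, unless stated otherwise, the $z_x$ are i.i.d.\
$N(0,1)$. Let $\mathcal M$ be the cone of arrays that are nondecreasing in each
index. The order of the indices is unknown along a given set
$I\subset\{1,\dots,d\}$ of axes, which may be empty. Let $G$ be the group of maps
$(\pi\theta)_x=\theta_{\pi_1(x_1),\dots,\pi_d(x_d)}$, where $\pi_i$ is any
permutation for $i\in I$ and the identity otherwise. The parameter spaces are
\[
\mathcal C=\bigcup_{\pi\in G}\pi\mathcal M,\qquad
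\Theta(V)=\{\theta\in\mathcal C:\max\theta-\min\theta\le V\}.
\]
We write $\nu=\max_{i\in I}n_i$, with $\nu=1$ if $I$ is empty. With $\|\cdot\|$ the
Euclidean norm, the minimax risk is
\[
R_N(\Theta,\epsilon)=\inf_{\tilde\theta}\sup_{\theta\in\Theta}
\E\|\tilde\theta-\theta\|^2 .
\]

The answer is expressed by a rate function $R(V,\epsilon)$, defined for all $d$ in
Section~\ref{sec:bounds}. For matrices,
\begin{equation}\label{eq:rate2}
R(V,\epsilon)\asymp\epsilon^2
+\min\{\sqrt n\,V\epsilon,\ n_2n_1^{1/3}V^{2/3}\epsilon^{4/3},\ n\epsilon^2\}
+\min\{\nu\epsilon^2,\ nV^2\}.
\end{equation}
Our main result, Theorem~\ref{thm:main}, gives a penalized least squares estimator
$\hat\theta$, not depending on $V$, such that
\begin{equation}\label{eq:main}
c_0R(V,\epsilon)\le R_N(\Theta(V),\epsilon)
\le\sup_{\Theta(V)}\E\|\hat\theta-\theta\|^2\le c_1R(V,\epsilon).
\end{equation}
The bounds are nonasymptotic and the constants depend only on $d$. The same tools
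give the exact minimax rate for pairwise comparisons under strong stochastic
transitivity (Theorem~\ref{thm:sst}), and the exact entropy of monotone functions
at the critical exponent (Theorem~\ref{thm:entropy}).

Multivariate isotonic estimation has a large literature, and we mention the work
closest to ours. For known order, Chatterjee, Guntuboyina \& Sen (2018) proved the
lower bound $n^{-1/2}$ per entry for matrices, and the upper bound
$n^{-1/2}\log^4n$ for least squares. Han et al.\ (2019) obtained $n^{-1/d}$ up to
logarithms in dimension $d$. Deng \& Zhang (2020) gave lower bounds for lattices of
every shape. Their block estimator matches these on cubic lattices with $d\ge3$,
but its risk bound loses a logarithm for $d=2$ and for some unbalanced lattices.
Gao \& Wellner (2007) showed that bounded monotone functions on $[0,1]^d$ have
$L_p$ entropy of order $\delta^{-\max\{d,(d-1)p\}}$ when $p\ne d/(d-1)$. At
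$p=d/(d-1)$ their upper bound has an extra logarithmic factor, which they
conjectured to be unnecessary. They removed it for entropy without bracketing
when $d\ge3$.

For unknown order, Chatterjee (2015) studied the estimation of a stochastically
transitive $m\times m$ matrix. Shah et al.\ (2017) placed its minimax risk per entry
between multiples of $1/m$ and $(\log m)^2/m$; see also Chatterjee \& Mukherjee
(2019). Mao, Pananjady \& Wainwright (2020) treated rectangular matrices at all
noise levels, and Pananjady \& Samworth (2022) treated arrays, again up to
logarithms. Liu \& Moitra (2020) and Pilliat, Carpentier \& Verzelen (2024) came
within subpolynomial and polylogarithmic factors, respectively, in polynomial time.
Mao, Weed \& Rigollet (2018) obtained a rate free of logarithms for noisy sorting,
where the only unknown of interest is the permutation. They did so by computing the
local entropy of the symmetric group in Kendall's distance.

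Our approach has parallels with the work of Johnstone \& Paul (2014) on linear inverse
problems. There a complexity penalty is imposed level by level, and an oracle
inequality bounds the risk by a sum of ``shell risks'' $R_j$, one for each
resolution level. No logarithm is lost when the $R_j$ decay geometrically from a
peak. In the critical case, where they do not, the sum is maximized under a
constraint that involves all levels at once.

Monotone matrices form such a critical case: about $\frac14\log_2n$ levels have
the same shell risk. For Besov balls the joint constraint is part of the definition
of the class. Here we derive one from monotonicity (Lemma~\ref{lem:budget}). It
shows that the levels share a single budget, so that the risk is the maximum of the
$R_j$ and not their sum. A second logarithm would arise from counting the $\nu!$
permutations. We avoid it by showing that the permuted copies of any monotone array
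behave like a set of dimension $O(\nu)$ (Lemma~\ref{lem:dimension}).

\textbf{Outline of the paper.} \
Section~\ref{sec:pen} describes penalized least squares over a general list of
models. Section~\ref{sec:bounds} specifies the list for monotone arrays and states
the results. The upper bounds are proved in Section~\ref{sec:upper} and the lower
bounds in Section~\ref{sec:lower}. Routine details are collected in the
Supplementary Material (SM). Throughout, $c$, $C$ and the constants implicit in
$\asymp$ are positive and depend only on $d$.

\section{Penalized estimation over a list of models}\label{sec:pen}

For the upper bounds the noise may be non-Gaussian and weakly correlated. We
require only that $\E z=0$ and
\begin{equation}\label{eq:mgf}
\E\exp\langle z,v\rangle\le\exp(\|v\|^2/2)\qquad\text{for all }v\in\mathbb R^n.
\end{equation}

Call a set \textit{$\delta$-separated} if its points are at mutual distance at
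least $\delta$. Fix $\kappa\ge2$. A nonempty set $\mathcal S\subset\mathbb R^n$ is a
\textit{model of dimension} $D\ge1$ if, for all $\delta>0$ and $t\ge1$, every
$\delta$-separated subset of $\mathcal S$ lying in a ball of radius $t\delta$ has at
most $(2t)^{\kappa D}$ points. By comparison of volumes, any nonempty subset of a
$D$-dimensional linear space qualifies.

Consider countably many models $\mathcal S_\mu$, with dimensions $D_\mu$ and with
code lengths $L_\mu\ge0$ satisfying
\begin{equation}\label{eq:kraft}
\sum_\mu e^{-L_\mu}\le4 .
\end{equation}
Let $\mathcal N_\mu$ be a maximal $\epsilon\sqrt{D_\mu}$-separated subset of
$\mathcal S_\mu$. With $\pen(\mu)=\zeta(D_\mu+L_\mu)$, define
\begin{equation}\label{eq:estimator}
(\hat\mu,\hat\theta)=\operatorname*{arg\,min}_{\mu,\ u\in\mathcal N_\mu}
\ \|y-u\|^2+\epsilon^2\pen(\mu).
\end{equation}
The constant $\zeta=\zeta(\kappa)$ is fixed in Proposition~\ref{prop:oracle}. Only
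finitely many pairs $(\mu,u)$ have criterion below any given value, so the minimum
is attained. Ties are broken in a fixed order. Penalization by code length goes
back to Barron \& Cover (1991). The use of nets and of a metric notion of dimension
follows Birg\'e (2006).

\section{Monotone arrays and the minimax bounds}\label{sec:bounds}

Let $J=\lceil\log_2n_1\rceil$. For $0\le j\le J$, the \textit{cells} of level $j$
are the nonempty sets obtained by partitioning $\mathbb L$ according to the value
of $(\lfloor2^jx_i/n_i\rfloor)_{i\le d}$. They form a grid with
\[
N_j=\prod_{i=1}^d\min(n_i,2^j)
\]
members, each containing between $2^{-d}n/N_j$ and $2^dn/N_j$ points. The cells are
the nodes of a tree with root $\mathbb L$. Each has at most $2^d$ children, and those
of level $J$ are single points. The noise in the average over a cell of level $j$
has order
\[
\epsilon_j=\epsilon\sqrt{N_j/n}.
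\]
This grows geometrically, as in an ill-posed problem: we always have
$1\le N_{j+1}/N_j\le2^d$, and $N_{j+1}\ge2N_j$ when $j+1<J$.

A \textit{labelled tree} $(T,a)$ consists of a finite set $T$ of cells and an
integer $a_Q\ge0$ for each $Q\in T$. The set $T$ contains the root and, with any
other cell, its parent and all children of that parent. The leaves of $T$ therefore
partition $\mathbb L$. The length of $(T,a)$ is accumulated level by level:
\begin{equation}\label{eq:length}
L(T,a)=\sum_j\ \sum_{Q\in T\text{ of level }j}\{1+2\log(2+a_Q)\}.
\end{equation}
It is checked in SM that
\begin{equation}\label{eq:krafttree}
\sum_{(T,a)}e^{-L(T,a)}\le1 .
\end{equation}
The penalty of Johnstone \& Paul (2014) would charge about $k\log(eN_j/k)$ for
selecting $k$ cells at level $j$. In (\ref{eq:length}) the selection is made only
among the children of the cells selected one level earlier, so its total cost is
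linear in the size of the tree. This device is familiar from Donoho (1997) and
Cohen et al.\ (2001).

Given thresholds $\tau_j>0$, define values recursively by
\begin{equation}\label{eq:values}
v_Q=v_P+\tau_ja_Q\qquad(Q\text{ of level }j\text{ with parent }P),
\end{equation}
where $v_P=0$ if $Q$ is the root. Let $v$ be the array equal to $v_Q$ on each leaf
$Q$. Its least monotone majorant, $A_x=\max_{x'\le x}v_{x'}$, is called a
\textit{template}. For $A\in\mathcal M$ put
\[
\mathcal S(A)=\{\pi(b_0\one+b_1A):\ b_0\in\mathbb R,\ b_1\ge0,\ \pi\in G\}.
\]

Our list has one model for each $\mu=(r,T,a)$, where $r\ge0$ is an integer. This
model is $\mathcal S(A)$, with $A$ the template obtained from $(T,a)$ and
$\tau_j=2^{-r}\sqrt{N_j}$. We set $D_\mu=\nu$ and $L_\mu=r+L(T,a)$.
Lemma~\ref{lem:dimension} justifies this dimension, with $\kappa$ depending only on
$d$. We add two models of code length zero: the constant arrays, with $D=1$, and
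all of $\mathcal C$, with $D=n$. Then (\ref{eq:kraft}) follows from
(\ref{eq:krafttree}). From now on $\hat\theta$ is the estimator
(\ref{eq:estimator}) for this list.

The shell risks and the rate function are
\begin{align}
R_j&=n\min\{\epsilon_j^2,\ V\epsilon_j2^{-j},\ V^22^{-j}\},\label{eq:shell}\\
R(V,\epsilon)&=\epsilon^2+\max_{0\le j\le J}R_j+\min\{\nu\epsilon^2,nV^2\}.
\label{eq:rate}
\end{align}
The levels fall into three zones.
\begin{itemize}
\item[(i)] ``Dense'' zone: $\epsilon_j\le V2^{-j}$, where $R_j=N_j\epsilon^2$.
\item[(ii)] ``Sparse'' zone: $V2^{-j}<\epsilon_j<V$, where $R_j=nV\epsilon_j2^{-j}$.
\item[(iii)] ``Small signal'' zone: $\epsilon_j\ge V$, where $R_j=nV^22^{-j}$.
\end{itemize}
For an $m\times m$ matrix with $V=\epsilon=1$, the sparse zone is $\sqrt m<2^j<m$,
and $R_j=m$ throughout it. This is the critical behavior described in
Section~\ref{sec:intro}.

\begin{theorem}\label{thm:main}
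Assume model (\ref{eq:model}). There are constants $c_0,c_1>0$, depending only on
$d$, such that (\ref{eq:main}) holds for all $n_1\ge\dots\ge n_d\ge1$, all $I$ and
all $V,\epsilon>0$. The last inequality in (\ref{eq:main}) holds for any centered
noise satisfying (\ref{eq:mgf}).
\end{theorem}

Next, a matrix $P\in[0,1]^{m\times m}$ with $P_{ab}+P_{ba}=1$ is \textit{strongly
stochastically transitive} (SST) if the $m$ items can be ranked so that
$P_{ac}\ge P_{bc}$ for all $c$ whenever $a$ is ranked above $b$. Suppose that,
independently over pairs, items $a$ and $b$ are compared with known probability
$q$, and that $a$ then wins with probability $P_{ab}$.

\begin{theorem}\label{thm:sst}
For all $m\ge2$ and $0<q\le1$, with absolute constants,
\[
\inf_{\hat P}\ \sup_{P\ \mathrm{SST}}\ \frac1{m^2}\,\E\|\hat P-P\|^2
\asymp\min\Big\{1,\frac1{mq}\Big\}.
\]
\end{theorem}

Finally, let $\mathcal F_d$ be the class of functions $[0,1]^d\to[0,1]$ that are
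nondecreasing in each variable. Let $H(\delta)$ be the logarithm of the least number
of $L_p$ balls of radius $\delta$ that cover $\mathcal F_d$. Define
$H_{[\,]}(\delta)$ in the same way, using brackets $\{f:g\le f\le g'\}$ with
$\|g'-g\|_p\le\delta$.

\begin{theorem}\label{thm:entropy}
Let $d\ge2$ and $p=d/(d-1)$. Then
$H(\delta)\asymp H_{[\,]}(\delta)\asymp\delta^{-d}$ as $\delta\to0$. In particular,
bivariate monotone functions have $L_2$ entropy of exact order $\delta^{-2}$.
\end{theorem}

\begin{remark}\label{rem:compute}
The estimator $\hat\theta$ is defined by exhaustive search. In Gaussian noise, the
rate $R(V,\epsilon)$ is also attained by fast algorithms in two cases (see SM). When
the order is known, dyadic CART attains it in $O(n)$ operations. When $d\ge3$,
$n_1=\dots=n_d$ and $\epsilon\le V\le n_1\epsilon$, it suffices to sort by slice sums
and then apply CART. We do not know whether the exact rate can be attained in
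polynomial time for matrices with unknown order, or whether unpenalized least
squares attains it.
\end{remark}

\section{Upper bound on the risk}\label{sec:upper}

\textbf{An oracle inequality.} \
The risk of (\ref{eq:estimator}) is controlled by the ideal risk
\[
\mathcal R(\theta,\epsilon)=\inf_\mu\ \inf_{u\in\mathcal S_\mu}
\ \|\theta-u\|^2+\epsilon^2(D_\mu+L_\mu).
\]
The following inequality is of a standard type. Its short proof is in SM.

\begin{proposition}\label{prop:oracle}
Under (\ref{eq:mgf}) and (\ref{eq:kraft}), there are constants $\zeta$ and $C_\kappa$,
depending only on $\kappa$, such that for all $\theta\in\mathbb R^n$,
\[
\E\|\hat\theta-\theta\|^2\le C_\kappa\mathcal R(\theta,\epsilon).
\]
If $\theta$ and all the models lie in $[0,1]^n$, then (\ref{eq:mgf}) is needed only
for $\|v\|_\infty\le1/\epsilon$.
\end{proposition}

\textbf{The dimension of a permuted template.} \
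The next lemma uses two facts. Sorting is a contraction, as was exploited by
Flammarion, Mao \& Rigollet (2019). Also, squared distance is superadditive along a
chain of ordered vectors. The latter takes the place of the properties of Kendall's
distance used by Mao, Weed \& Rigollet (2018).

\begin{lemma}\label{lem:dimension}
There is $\kappa=\kappa(d)$ such that $\mathcal S(A)$ is a model of dimension $\nu$
for every $A\in\mathcal M$.
\end{lemma}

\begin{proof}
Let $W$ be a nonempty $\delta$-separated subset of $\mathcal S(A)$ in a ball of radius
$t\delta$. The group $G$ acts by isometries and preserves $\mathcal S(A)$, so we may
assume that some $w_0\in W$ lies in $\mathcal M$. For each $w\in W$ fix a
representation $w=\pi M$ with $M=b_0\one+b_1A$ and $b_1\ge0$. Write $\pi_iM$ for the
array in which only axis $i$ is permuted.

Replacing $\pi_i$ by the identity puts every fibre along axis $i$ in increasing
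order. The fibres of $w_0$ are increasing, so by the rearrangement inequality this
does not increase the distance to $w_0$. Doing this on all axes, or on all but one,
gives
\[
\|M-w_0\|\le2t\delta,\qquad\|\pi_iM-w_0\|\le2t\delta\quad(i\in I).
\]
Let $\eta=\delta/(d+3)$. The arrays $M$ lie in a ball of radius $2t\delta$ in the
cone $\{b_0\one+b_1A:b_1\ge0\}$, which spans at most two dimensions. Hence each is
within $\eta$ of some $M'$ from a fixed set of at most $Ct^2$ points of this cone.
Then $M'\in\mathcal M$ and
\begin{equation}\label{eq:displace}
\|\pi_iM'-M'\|\le4t\delta+2\eta\le5t\delta .
\end{equation}

Fix $M'$ and $i\in I$, and let $\rho=\eta/\sqrt{n_i}$. Let
$S_0\le\dots\le S_{n_i-1}$ be the slices of $M'$ obtained by fixing the $i$th index.
Put $s_0=0$, and let $s_{k+1}$ be the first $s>s_k$ with $\|S_s-S_{s_k}\|>\rho$, as
long as one exists. Let $\gamma(s)$ be the largest $k$ with $s_k\le s$. Since the
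slices are ordered, $\gamma(s)=\gamma(s')$ implies $\|S_s-S_{s'}\|\le\rho$. The
increments $S_{s_{k+1}}-S_{s_k}$ have nonnegative entries, and hence nonnegative
inner products. Therefore
\[
\|S_s-S_{s'}\|^2\ge(|\gamma(s)-\gamma(s')|-1)\rho^2\qquad\text{for all }s,s'.
\]
By (\ref{eq:displace}), the integer vector
$g_i=(\gamma(\pi_i(s))-\gamma(s))_{0\le s<n_i}$ satisfies
\[
\|g_i\|_1\le n_i+25t^2\delta^2/\rho^2\le B:=\lceil Ct^2n_i\rceil .
\]
The number of such vectors is at most
$2^{n_i}\binom{n_i+B}{n_i}\le(Ct^2)^{n_i}$.

Suppose that $w=\pi M$ and $\tilde w=\tilde\pi\tilde M$ in $W$ have the same $M'$ and
the same vectors $g_i$, $i\in I$. Then
$\|\pi_iM'-\tilde\pi_iM'\|^2\le n_i\rho^2=\eta^2$. Permutations of different axes
commute and are isometries, so changing one axis at a time gives
$\|\pi M'-\tilde\pi M'\|\le d\eta$. Thus $\|w-\tilde w\|\le(d+2)\eta<\delta$, and
$w=\tilde w$. It follows that
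$|W|\le Ct^2\prod_{i\in I}(Ct^2)^{n_i}\le(2t)^{\kappa\nu}$.
\end{proof}

\textbf{A constraint shared by all levels.} \
The next two lemmas hold in two settings. In the \textit{lattice setting}, $f$ is a
member of $\mathcal M$ with values in $[0,1]$. In the \textit{continuous setting},
$f\in\mathcal F_d$, the cells are the dyadic cubes partitioning $[0,1]^d$,
$N_j=2^{jd}$ and $J=\infty$. The definitions (\ref{eq:length}) and (\ref{eq:values})
and the inequality (\ref{eq:krafttree}) apply to both.

Write $\osc(Q)=\sup_Qf-\inf_Qf$. Call a positive nondecreasing sequence $(\tau_j)$
\textit{admissible} if $\tau_{j+1}\ge\sqrt2\,\tau_j$ whenever $j+1<J$. A cell $Q$ of
level $j$ is \textit{active} if $\osc(Q)>\tau_j$. Only the finitely many levels with
$j<J$ and $\tau_j<1$ can contain active cells.

\begin{lemma}\label{lem:budget}
Let $(\tau_j)$ be admissible, and let $k_j$ be the number of active cells of level
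$j$. Then
\begin{equation}\label{eq:budget}
\sum_j2^j\tau_j\,\frac{k_j}{N_j}\le C .
\end{equation}
\end{lemma}

A bound on each separate term follows by telescoping along diagonals. What we need
is the bound on the sum. The one-dimensional step below is a weak-type inequality of
the kind proved for functions of bounded variation by Cohen et al.\ (2003).

\begin{proof}
All levels in this proof satisfy $j<J$ and $\tau_j<1$. Let $h_j=2^{1-j}$. For a
nondecreasing $F:\mathbb R\to[0,1]$, put
$E_j=\{t:F(t+h_j)-F(t-h_j)>\tau_j\}$. We first show that
\begin{equation}\label{eq:oned}
\sum_j2^j\tau_j|E_j|\le48,
\end{equation}
where $|E_j|$ is Lebesgue measure.

Let $\mathcal I_j$ be a maximal family of disjoint intervals $[t-h_j,t+h_j]$ with
$t\in E_j$. It has at most $1/\tau_j$ members. Every point of $E_j$ is within $2h_j$
of the center of one of them, so $2^j|E_j|\le8\,\#\mathcal I_j$.

Now go through the intervals of all levels, \textit{starting with the shortest}, and
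keep an interval if it is disjoint from those already kept. The kept intervals are
disjoint, and $F$ increases by more than $\tau_l$ over a kept interval of level $l$.
So the thresholds of the kept intervals sum to at most $1$. A discarded interval of
level $j$ meets a kept interval of some level $l>j$. A kept interval of level $l$
meets at most two members of $\mathcal I_j$ for each $j<l$, because these are disjoint
and longer. Hence
\[
\sum_j\tau_j\,\#\mathcal I_j\le\sum_{\text{kept}}\Big(\tau_l+2\sum_{j<l}\tau_j\Big)
\le\Big(1+\frac2{\sqrt2-1}\Big)\sum_{\text{kept}}\tau_l\le6,
\]
where $l$ denotes the level of the kept interval. This proves (\ref{eq:oned}).

To pass to dimension $d$, we define a monotone $\tilde f:\mathbb R^d\to[0,1]$ and a
box $\tilde Q\subset[0,1]^d$ for each cell $Q$. In the continuous setting,
$\tilde Q=Q$, and $f$ is extended by truncating each coordinate to $[0,1]$. In the
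lattice setting, let $x_i(u)$ be $\lfloor n_iu_i\rfloor$ truncated to $[0,n_i-1]$,
and put
\[
\tilde f(u)=f_{x(u)},\qquad\tilde Q=\{u\in[0,1)^d:x(u)\in Q\}.
\]
Here, along each axis, either a cell $Q$ of level $j$ has only one index, or
$1/n_i<2^{-j}$ and the side of $\tilde Q$ is at most $2^{-j}+1/n_i<h_j$.

In both settings, then, the boxes of level $j$ are disjoint, have volume at least
$2^{-d}/N_j$, and satisfy
\[
\osc(Q)\le\tilde f(u+h_j\one)-\tilde f(u-h_j\one)\qquad\text{for all }u\in\tilde Q .
\]
Write $u=(u',0)+t\one$. This change of variables has unit Jacobian, and
$u'\in[-1,1]^{d-1}$ when $u\in[0,1]^d$. If $u$ lies in the box of an active cell of
level $j$, then $t\in E_j$ for the nondecreasing function
$F(t)=\tilde f((u',0)+t\one)$. Apply Fubini's theorem to the unions of these boxes
and use (\ref{eq:oned}) on each line. This gives
$\sum_j2^j\tau_j\,2^{-d}k_j/N_j\le48\cdot2^{d-1}$.
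\end{proof}

To pay for the labels, we count active cells with multiplicity. For $l\ge0$, let
$k_{jl}$ be the number of cells of level $j$ with $\osc(Q)>2^l\tau_j$, and let
$K_j=\sum_{l\ge0}k_{jl}$. The sequence $(2^l\tau_j)_j$ is admissible for each $l$, so
Lemma~\ref{lem:budget} gives
\begin{equation}\label{eq:K}
k_{jl}\le N_j\min\Big\{1,\frac{C2^{-l}}{2^j\tau_j}\Big\},\qquad
\sum_j2^j\tau_j\frac{K_j}{N_j}\le C .
\end{equation}

\begin{lemma}\label{lem:code}
Let $(\tau_j)$ be admissible. There is a labelled tree such that
$v_Q\le f\le v_Q+2\tau_j$ on every leaf $Q$ of level $j$, and
\[
\#T\le L(T,a)\le1+2\log(2+\tau_0^{-1}\inf f)+C\sum_jK_j .
\]
\end{lemma}

\begin{proof}
The parent of an active cell is active. So the root and the children of all active
cells form a tree $T$, whose leaves are not active. Working down from the root, put
$a_Q=\lfloor(\inf_Qf-v_P)/\tau_j\rfloor$ for $Q$ of level $j$ with parent $P$. By
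induction, $a_Q\ge0$ and $0\le\inf_Qf-v_Q<\tau_j$. This gives the bounds on the
leaves.

The root has label at most $\tau_0^{-1}\inf f$. If $P$ is active of level $j$ and $Q$
is one of its children, then
\[
2+a_Q\le2+(\osc(P)+\tau_j)/\tau_{j+1}\le4\osc(P)/\tau_j .
\]
The cell $P$ contributes $\lceil\log_2(\osc(P)/\tau_j)\rceil\ge1$ to $K_j$. Its
children contribute at most $C$ times this number to (\ref{eq:length}).
\end{proof}

\textbf{Summing over the shells.} \
Let $\theta=\pi M\in\Theta(V)$, with $M\in\mathcal M$. By
Proposition~\ref{prop:oracle} and Lemma~\ref{lem:dimension}, the upper bound in
Theorem~\ref{thm:main} will follow from
\begin{equation}\label{eq:ideal}
\mathcal R(\theta,\epsilon)\le CR(V,\epsilon).
\end{equation}

If $nV^2\le\nu\epsilon^2$, the constant array $(\min\theta)\one$ gives
$\mathcal R(\theta,\epsilon)\le nV^2+\epsilon^2\le R(V,\epsilon)$. If level $J$ is
dense, the model $\mathcal C$ gives $\mathcal R(\theta,\epsilon)\le n\epsilon^2=R_J$.
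Suppose from now on that neither case occurs. Then $\epsilon_0<V$, and there is a
last dense level $j_*$, with $0\le j_*<J$.

Choose $r\ge0$ so that $\epsilon_0/V\le2^{-r}<2\epsilon_0/V$. The thresholds
$\tau_j=2^{-r}\sqrt{N_j}$ are admissible, and
$\epsilon_j/V\le\tau_j<2\epsilon_j/V$. Apply Lemma~\ref{lem:code} to
$f=(M-\min M)/V$, and let $A$ be the resulting template. Since $f$ is monotone,
$v\le A\le f$. The array $u=\pi\{(\min M)\one+VA\}$ lies in $\mathcal S(A)$. A leaf of
level $j$ contributes at most $2^d(n/N_j)(2V\tau_j)^2\le C\epsilon^2$ to
$\|\theta-u\|^2$. Hence
\begin{equation}\label{eq:general}
\mathcal R(\theta,\epsilon)\le C\epsilon^2\Big(\nu+r+\sum_jK_j\Big).
\end{equation}

\textit{``Dense'' zone:} \
Level $j_*+1$ is not dense, and $2^j\epsilon_j$ grows by a factor of at most
$2^{1+d/2}$ per level. Therefore
\[
2^j\tau_j\ge2^{-(1+d/2)(j_*+1-j)}\qquad(j\le j_*).
\]
The first bound in (\ref{eq:K}) now gives $K_j\le CN_j(j_*+1-j)$. Taking $j=0$ in the
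display gives $r\le C(j_*+1)\le CN_{j_*}$. As $N_j\le2^{j-j_*}N_{j_*}$, the terms
decay geometrically away from $j_*$, and
\[
\epsilon^2\Big(r+\sum_{j\le j_*}K_j\Big)\le C\epsilon^2N_{j_*}=CR_{j_*}.
\]

\textit{``Sparse'' zone:} \
Here there need be no decay, and we use the joint constraint. At a sparse level,
\[
\epsilon^2K_j=n\epsilon_j^2\frac{K_j}{N_j}
=R_j\,\frac{2^j\epsilon_j}{V}\,\frac{K_j}{N_j}\le R_j\,2^j\tau_j\frac{K_j}{N_j}.
\]
By the second bound in (\ref{eq:K}), the sum over all sparse levels is at most
$C\max_jR_j$.

\textit{``Small signal'' zone:} \
Here $\tau_j\ge1$, so $K_j=0$.

Since $\nu\epsilon^2<nV^2$, substitution in (\ref{eq:general}) proves
(\ref{eq:ideal}).

\textbf{Pairwise comparisons.} \
An SST matrix belongs to $\Theta(1)$, with $d=2$, $n_1=n_2=m$ and $I=\{1,2\}$. Let
$X_{ab}$ be $1$ if $a$ beats $b$, $-1$ if $b$ beats $a$, and $0$ otherwise. Put
\[
y_{ab}=\tfrac12+X_{ab}/(2q),\qquad\epsilon=q^{-1/2},\qquad z=(y-P)/\epsilon .
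\]
Then $\E z=0$, and
\[
\langle z,v\rangle=\sum_{a<b}s_{ab}(X_{ab}-\E X_{ab}),\qquad
s_{ab}=\frac{v_{ab}-v_{ba}}{2\sqrt q}.
\]
If $\|v\|_\infty\le1/\epsilon$, then $|s_{ab}|\le1$. Using $e^x\le1+x+x^2$ for
$|x|\le1$, together with $\E X_{ab}^2=q$, we obtain
\[
\E e^{\langle z,v\rangle}\le\exp\Big(q\sum_{a<b}s_{ab}^2\Big)\le e^{\|v\|^2/2}.
\]

Intersect every model with $[0,1]^{m\times m}$ and use the last sentence of
Proposition~\ref{prop:oracle}. The approximations used to prove (\ref{eq:ideal}) take
values between $\min\theta$ and $\max\theta$, so that bound is unaffected. Since
$R_j\le nV\epsilon_j2^{-j}\le m\epsilon$ and $\epsilon\ge1$, the risk is at most
$Cm\epsilon^2=Cm/q$. It is also at most $m^2$. This is the upper bound in
Theorem~\ref{thm:sst}.

\textbf{Entropy.} \
In the continuous setting take $\tau_j=\lambda2^{j(d-1)}$, with $0<\lambda<1$. Then
$2^j\tau_j/N_j=\lambda$ at every level, and (\ref{eq:K}) gives
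$\sum_jK_j\le C/\lambda$. Lemma~\ref{lem:code} assigns to each $f\in\mathcal F_d$ a
labelled tree with $\#T\le L(T,a)\le C/\lambda$. By (\ref{eq:krafttree}) there are at
most $e^{C/\lambda}$ such trees.

Each tree determines a bracket $[g,g']$ containing $f$, namely $[v_Q,v_Q+2\tau_j]$ on
a leaf $Q$ of level $j$. Because $(d-1)p=d$, that leaf contributes
$2^{-jd}(2\tau_j)^p=(2\lambda)^p$ to $\|g'-g\|_p^p$. Thus
$\|g'-g\|_p\le C\lambda^{1-1/p}=C\lambda^{1/d}$. Taking $\lambda=c\delta^d$ yields
\[
H(\delta)\le H_{[\,]}(\delta)\le C\delta^{-d}.
\]

\section{Lower bound on the risk}\label{sec:lower}

The lower bounds are essentially known. The inequality $H(\delta)\ge c\delta^{-d}$,
for small $\delta$ and $p=d/(d-1)$, is part of Theorem~1.1 of Gao \& Wellner (2007),
and completes the proof of Theorem~\ref{thm:entropy}. For the risk we give short
proofs in our notation. The shell construction uses antichains, as in Han et al.\
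(2019) and Deng \& Zhang (2020). For the permutation terms, compare Shah et al.\
(2017) and Mao, Pananjady \& Wainwright (2020).

\textbf{Reduction to hypercubes.} \
Suppose that $\Theta$ contains $\theta^0+\sum_k\omega_ku_k$ for all
$\omega_k\in\{0,1\}$, where the $u_k$ have disjoint supports and
$\|u_k\|\le C\epsilon$. Under the uniform prior on $\omega$, the projections of $y$ on
the $u_k$ give independent two-point Gaussian problems with bounded signal-to-noise
ratio. Adding their Bayes risks gives
\begin{equation}\label{eq:cube}
R_N(\Theta,\epsilon)\ge c\sum_k\|u_k\|^2 .
\end{equation}

\textbf{Lower bound: a single shell.} \
Fix $j$, and index the cells of level $j$ by the grid
$\prod_i\{0,\dots,\min(n_i,2^j)-1\}$. Let the height $h(Q)<d2^j$ be the sum of the
indices of $Q$. Put $\eta=\min(\epsilon_j,V)$ and
$s=\min(\lfloor V/\eta\rfloor,d2^j)$. Choose a set $B\subset\{0,\dots,d2^j-1\}$ of $s$
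heights that accounts for at least a fraction $s/(d2^j)$ of the cells. On the cell
$Q$, set
\[
\theta=\eta\,\#\{b\in B:b<h(Q)\}+\eta\,\omega_Q\,1\{h(Q)\in B\},
\qquad\omega_Q\in\{0,1\}.
\]
Height increases strictly between distinct comparable cells, so $\theta$ is monotone.
Its values lie in $[0,s\eta]\subset[0,V]$. Each perturbation has squared norm at most
$2^d(n/N_j)\epsilon_j^2=2^d\epsilon^2$. By (\ref{eq:cube}),
\[
R_N(\Theta(V),\epsilon)\ge cn\eta^2s2^{-j}
\ge cn\min\{\eta^2,\eta V2^{-j}\}\ge cR_j .
\]

\textbf{Lower bound: the remaining terms.} \
The class $\Theta(V)$ contains the line of constant arrays, so its minimax risk is at
least $\epsilon^2$. If $I$ is nonempty, choose $i\in I$ with $n_i=\nu$, and let
$\eta=\min(V,\epsilon\sqrt{\nu/n})$. Every array that depends only on $x_i$ and takes
values in $\{0,\eta\}$ belongs to $\Theta(V)$. Hence (\ref{eq:cube}) gives the lower
bound $cn\eta^2=c\min(\nu\epsilon^2,nV^2)$. If $I$ is empty, this term is at most
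$\epsilon^2$. Theorem~\ref{thm:main} follows.

\textbf{Lower bound: pairwise comparisons.} \
Let $\eta=\frac14\min\{1,(mq)^{-1/2}\}$ and
$P_{ab}=\frac12+\eta(\omega_a-\omega_b)$, where $\omega_a\in\{0,1\}$ for $a\le m/2$
and $\omega_a=0$ otherwise. These matrices are SST, with entries in $[1/4,3/4]$.
Changing one $\omega_a$ changes the law of the data by Kullback--Leibler divergence at
most $\frac{16}3mq\eta^2\le\frac13$. By Pinsker's inequality, under the uniform prior
every guess of $\omega_a$ is wrong with probability at least $c$.

Given $\hat P$, guess the value of $\omega_a$ that best fits the entries
$\hat P_{ab}$ with $b>m/2$. A wrong guess forces squared error at least $m\eta^2/8$ on
these entries. Summing over $a\le m/2$ gives Bayes risk at least $cm^2\eta^2$, which
completes the proof of Theorem~\ref{thm:sst}.

\section*{References}
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep1pt}\small
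\item Barron, AR \& Cover, TM (1991), `Minimum complexity density estimation,'
\emph{IEEE Transactions on Information Theory}, \textbf{37}, 1034--1054.
\item Birg\'e, L (2006), `Model selection via testing: an alternative to (penalized)
maximum likelihood estimators,' \emph{Annales de l'Institut Henri Poincar\'e,
Probabilit\'es et Statistiques}, \textbf{42}, 273--325.
\item Birg\'e, L \& Massart, P (2001), `Gaussian model selection,' \emph{Journal of the
European Mathematical Society}, \textbf{3}, 203--268.
\item Chatterjee, Sourav (2015), `Matrix estimation by universal singular value
thresholding,' \emph{Annals of Statistics}, \textbf{43}, 177--214.
\item Chatterjee, Sabyasachi, Guntuboyina, A \& Sen, B (2018), `On matrix estimation
under monotonicity constraints,' \emph{Bernoulli}, \textbf{24}, 1072--1100.
\item Chatterjee, Sabyasachi \& Mukherjee, S (2019), `Estimation in tournaments and
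graphs under monotonicity constraints,' \emph{IEEE Transactions on Information
Theory}, \textbf{65}, 3525--3539.
\item Cohen, A, Dahmen, W, Daubechies, I \& DeVore, R (2001), `Tree approximation and
optimal encoding,' \emph{Applied and Computational Harmonic Analysis}, \textbf{11},
192--226.
\item Cohen, A, Dahmen, W, Daubechies, I \& DeVore, R (2003), `Harmonic analysis of the
space BV,' \emph{Revista Matem\'atica Iberoamericana}, \textbf{19}, 235--263.
\item Deng, H \& Zhang, CH (2020), `Isotonic regression in multi-dimensional spaces and
graphs,' \emph{Annals of Statistics}, \textbf{48}, 3672--3698.
\item Donoho, DL (1997), `CART and best-ortho-basis: a connection,' \emph{Annals of
Statistics}, \textbf{25}, 1870--1911.
\item Flammarion, N, Mao, C \& Rigollet, P (2019), `Optimal rates of statistical
seriation,' \emph{Bernoulli}, \textbf{25}, 623--653.
\item Gao, F \& Wellner, JA (2007), `Entropy estimate for high-dimensional monotonic
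functions,' \emph{Journal of Multivariate Analysis}, \textbf{98}, 1751--1764.
\item Han, Q, Wang, T, Chatterjee, S \& Samworth, RJ (2019), `Isotonic regression in
general dimensions,' \emph{Annals of Statistics}, \textbf{47}, 2440--2471.
\item Johnstone, IM \& Paul, D (2014), `Adaptation in some linear inverse problems,'
\emph{Stat}, \textbf{3}, 187--199; arXiv:1310.7149.
\item Liu, A \& Moitra, A (2020), `Better algorithms for estimating non-parametric
models in crowd-sourcing and rank aggregation,' \emph{Conference on Learning Theory}.
\item Mao, C, Pananjady, A \& Wainwright, MJ (2020), `Towards optimal estimation of
bivariate isotonic matrices with unknown permutations,' \emph{Annals of Statistics},
\textbf{48}, 3183--3205.
\item Mao, C, Weed, J \& Rigollet, P (2018), `Minimax rates and efficient algorithms for
noisy sorting,' \emph{Algorithmic Learning Theory}.
\item Pananjady, A \& Samworth, RJ (2022), `Isotonic regression with unknown
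permutations: statistics, computation and adaptation,' \emph{Annals of Statistics},
\textbf{50}, 324--350.
\item Pilliat, E, Carpentier, A \& Verzelen, N (2024), `Optimal rates for ranking a
permuted isotonic matrix in polynomial time,' \emph{ACM--SIAM Symposium on Discrete
Algorithms}.
\item Zhang, CH (2002), `Risk bounds in isotonic regression,' \emph{Annals of
Statistics}, \textbf{30}, 528--555.
\end{list}

\newpage
\section*{Supplementary Material}

\subsubsection*{Proof of equation (\ref{eq:krafttree}):}

Let $w=e^{-1}\sum_{a\ge0}(2+a)^{-2}<1/2$. Let $W_h(Q)$ be the sum of $e^{-L}$ over
labelled trees rooted at $Q$ and of depth at most $h$. The root is either a leaf or
has all its children in the tree. So $W_0(Q)=w$, and
\[
W_h(Q)\le w\Big(1+\prod_{Q'\text{ child of }Q}W_{h-1}(Q')\Big).
\]
By induction, $W_h(Q)\le2w<1$ for all $h$ and $Q$. Now let $h\to\infty$.

\subsubsection*{Proof of Proposition \ref{prop:oracle}:}

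Define
\[
Z=\sup_{\mu,\ u\in\mathcal N_\mu}\Big\{2\epsilon\langle z,u-\theta\rangle
-\tfrac12\|u-\theta\|^2-\epsilon^2\pen(\mu)\Big\}.
\]
For any $\mu$ and $u\in\mathcal N_\mu$, the definition (\ref{eq:estimator}) gives
\[
\tfrac12\|\hat\theta-\theta\|^2\le\|u-\theta\|^2+\epsilon^2\pen(\mu)
-2\epsilon\langle z,u-\theta\rangle+Z .
\]
The inner product has mean zero. Every point of $\mathcal S_\mu$ is within
$\epsilon\sqrt{D_\mu}$ of $\mathcal N_\mu$, and $D_\mu\ge1$. It therefore suffices to
show that $\E Z\le8\epsilon^2\log4$.

Applying (\ref{eq:mgf}) with $v=(u-\theta)/(4\epsilon)$, we get
\[
\E e^{Z/(8\epsilon^2)}\le\sum_\mu e^{-\pen(\mu)/8}
\sum_{u\in\mathcal N_\mu}e^{-\|u-\theta\|^2/(32\epsilon^2)}.
\]
Group the points $u$ by the integer $t\ge1$ for which
$t-1\le\|u-\theta\|/(\epsilon\sqrt{D_\mu})<t$. The inner sum is at most
\[
\sum_{t\ge1}\big\{(2t)^\kappa e^{-(t-1)^2/32}\big\}^{D_\mu}\le B_\kappa^{D_\mu},
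\qquad B_\kappa=\sum_{t\ge1}(2t)^\kappa e^{-(t-1)^2/32}.
\]
Take $\zeta=8\log B_\kappa$, which exceeds $8$. Then (\ref{eq:kraft}) gives
$\E e^{Z/(8\epsilon^2)}\le4$, and Jensen's inequality finishes the proof. If $\theta$
and the models lie in $[0,1]^n$, every $v$ used here has $\|v\|_\infty\le1/\epsilon$.

\subsubsection*{Verification of equation (\ref{eq:rate2}):}

Let $d=2$ and $s=\sqrt n\,V/\epsilon$. The claim is that
\[
\epsilon^2+\max_jR_j\asymp\epsilon^2\big(1+\min\{s,(n_2s)^{2/3},n\}\big).
\]
If $s<1$, both sides have order $\epsilon^2$. Let $s\ge1$. In (\ref{eq:shell}) the
first term increases with $j$, the other two do not, and consecutive shell risks are
comparable. Hence $\max_jR_j\asymp\epsilon^2N_{j_*}$, where $j_*\le J$ is the last
level with $2^j\sqrt{N_j}\le s$. We have $N_{j_*}\asymp s$ for $s\le n_2^2$, then
$N_{j_*}\asymp(n_2s)^{2/3}$ for $n_2^2\le s\le n_1\sqrt n$, and $N_{j_*}\asymp n$ for
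larger $s$. In each range this is the least of the three quantities.

\subsubsection*{Details on Remark \ref{rem:compute}:}

Let $\Pi_T$ be the projection on arrays that are constant on the leaves of $T$.
Dyadic CART (Donoho, 1997) minimizes $\|y-\Pi_Ty\|^2+\zeta'\epsilon^2\#T$ by pruning
from the leaves upward. There are $\sum_jN_j\le3n$ cells, so this takes $O(n)$
operations.

We use the following result of Birg\'e \& Massart (2001). For linear models with
dimensions $D_\mu\ge1$ and $\sum e^{-L_\mu}\le1$, in Gaussian white noise, suppose that
the penalty is at least a sufficiently large multiple of $D_\mu+L_\mu$. Then the risk
of penalized least squares is at most a constant times the least sum of squared bias
and $\epsilon^2$ times the penalty. There are at most $2^k$ trees with $k$ nodes, so
for a large constant $\zeta'$ the risk of CART is at most
\[
C\min_T\{\|\theta-\Pi_T\theta\|^2+\epsilon^2\#T\}.
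\]
For $\theta\in\mathcal M$ with range at most $V$, this is at most
$C(\epsilon^2+\max_jR_j)$. To see this, follow the proof of (\ref{eq:ideal}) with
$\nu=1$, using in its three cases the root alone, the full tree, and the tree of
Lemma~\ref{lem:code}.

For unknown order we first sort by slice sums, as in the Borda count studied by
Chatterjee \& Mukherjee (2019) and Pananjady \& Samworth (2022). Let $z'$ be an
independent copy of $z$, so that $y^\pm=y\pm\epsilon z'$ are independent. Along each
axis $i\in I$, order the slices by their sums in $y^+$. After this reordering the mean
is $\pi M$, where $M\in\mathcal M$ and $\pi$ is independent of $y^-$.

Let $\sigma_s$ be the sum of slice $s$ of $M$ along axis $i$, and let $\hat\sigma_s$ be
the corresponding sum in $y^+$. The slices are ordered and their entries differ by at
most $V$. Since sorting is a contraction in $\ell_1$,
\[
\|\pi_iM-M\|^2\le V\sum_s|\sigma_{\pi_i(s)}-\sigma_s|
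\le2V\sum_s|\hat\sigma_s-\sigma_s|.
\]
The right side has mean at most $CV\epsilon\sqrt{nn_i}$. Changing one axis at a time
gives $\E\|\pi M-M\|^2\le CV\epsilon\sqrt{n\nu}$.

Apply CART to the reordered $y^-$, with noise level $\sqrt2\,\epsilon$, and undo the
reordering. Conditioning on $y^+$ shows that the risk is at most
\[
C\big(\epsilon^2+\max_jR_j+V\epsilon\sqrt{n\nu}\big).
\]
If $d\ge3$, the lattice is cubic and $\epsilon\le V\le n_1\epsilon$, then
$V\epsilon\sqrt{n\nu}\le nV\epsilon/n_1\le CR_J$. The risk is then at most
$CR(V,\epsilon)$.

\end{document}
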